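# A covariant, well-posed boundary condition for the vacuum Einstein equations on arbitrary timelike boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma$, $A$, $H$ be the induced metric, second fundamental form and mean curvature of a timelike boundary in spacetime dimension $n+1\ge4$. We show that prescribing
$$\gamma+\varepsilon\Big(A+\frac{H}{n-2}\gamma\Big)+\varepsilon^2\operatorname{Ric}_\gamma$$
gives a locally well-posed initial boundary value problem for the vacuum Einstein equations. This holds near every smooth, spatially compact solution, for all sufficiently small constants $\varepsilon>0$. It settles, locally in time, Friedrich's geometric uniqueness problem without any condition on the geometry of the boundary.

## 1. Introduction

Let $\Sigma$ be a compact $n$-manifold with boundary, $n\ge3$. Put $M=[0,\tau]\times\Sigma$ and $\mathcal C=[0,\tau]\times\partial\Sigma$. We consider smooth Lorentzian metrics $g$ on $M$ for which the slices $\Sigma_t$ are spacelike and $\mathcal C$ is timelike. *Vacuum* means $\operatorname{Ric}_g=\Lambda g$, with $\Lambda\in\mathbb R$ fixed. We write $\nu$ for the outward unit normal of $\mathcal C$, $A(X,Y)=g(\nabla_X\nu,Y)$, and $H=\operatorname{tr}_\gamma A$.

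Friedrich [12] asked whether the initial boundary value problem has a covariant formulation, in which two solutions are isometric exactly when their data are isomorphic. In particular, he asked whether this is possible "without imposing conditions on the geometry of the boundary". An and Anderson [5] describe the existence of well-posed geometric boundary data as a longstanding open question; see also [7].

### Previous results

- Friedrich–Nagy [13] and Kreiss–Reula–Sarbach–Winicour [15] proved well-posedness with boundary data that depend on a frame or a gauge. An–Anderson obtained geometric uniqueness after adjoining a gauge field [1]. They also proved well-posedness for "twisted Dirichlet" data, which are not diffeomorphism invariant [4].
- Fournodavlos–Smulevici [11] proved existence and geometric uniqueness for totally geodesic and umbilic boundaries.
- An–Anderson [3] proved that prescribing $\gamma$ is well posed under a convexity assumption: $\pm(H\gamma-A)$ must be a Lorentz metric sharing a timelike direction with $\gamma$. To my knowledge this is the strongest previous result with covariant data on a finite boundary.
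- Prescribing $\gamma$, or $A$, is ill posed where $A=0$ [2]. Prescribing the conformal class $[\gamma]$ and $H$, conjectured in [2] to be well posed, is linearly ill posed at the round cylinder in Minkowski space (Liu–Reall–Santos–Wiseman [16]).

### The new result

For a constant $\varepsilon>0$ define
$$\gamma_\varepsilon(g)=\gamma+\varepsilon\Big(A+\frac{H}{n-2}\gamma\Big)+\varepsilon^2\operatorname{Ric}_\gamma,\qquad b_\varepsilon(g)=\gamma+\varepsilon\,\frac{n-2}{n-1}(H\gamma-A).$$
The map $(\gamma,A)\mapsto(\gamma,\gamma_\varepsilon)$ is a bijection, so $\gamma_\varepsilon$ is exactly half of the Cauchy data of $g$ on $\mathcal C$.

Given a vector field $T$ on $\mathcal C$, call a quadratic form $B$ on $T^*\mathcal C$ *$T$-hyperbolic* if $B(dt,dt)<0$ and $B$ is positive definite on the annihilator of $T$. Call $g$ **$\varepsilon$-regular** if $\gamma_\varepsilon$ is nondegenerate and $b_\varepsilon$, with indices raised by $\gamma$, is $T$-hyperbolic for some future timelike $T$. The field $T$ is not part of the data.

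Regularity is an open condition. Since $\gamma_\varepsilon$ and $b_\varepsilon$ tend to $\gamma$ as $\varepsilon\to0$, **every metric is $\varepsilon$-regular for all sufficiently small $\varepsilon$.**

A *data set* consists of:

- Cauchy data $(q,K)$ on $\Sigma$ satisfying the vacuum constraints;
- a nondegenerate symmetric tensor $\hat\gamma$ on $\mathcal C$;
- a *corner datum*, namely a Lorentzian inner product on $TM|_{\partial\Sigma}$ which extends $q$ and makes $\mathcal C$ timelike. It records the initial velocity of the boundary.

A *solution* is a metric which induces the Cauchy and corner data and satisfies
$$\operatorname{Ric}_g=\Lambda g\ \text{ in }M,\qquad \gamma_\varepsilon(g)=\hat\gamma\ \text{ on }\mathcal C.\tag{1.1}$$
A *formal solution* induces the same data, is $\varepsilon$-regular at $t=0$, and satisfies (1.1) to infinite order at $t=0$. The data are *compatible* if a formal solution exists.

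**Theorem 1.** *Let $n\ge3$, $\Lambda\in\mathbb R$ and $\varepsilon>0$.*

**(a) Existence.** *Every compatible data set has an $\varepsilon$-regular solution for some $\tau>0$.*

**(b) Geometric uniqueness.** *Two $\varepsilon$-regular solutions with the same data are related near $\Sigma$ by a diffeomorphism fixing $\Sigma$ and $\mathcal C$ pointwise.*

**(c) Stability.** *Let $g$ be an $\varepsilon$-regular solution on $[0,\tau]\times\Sigma$. If a sequence of compatible data sets converges in $C^\infty$ to the data of $g$, then all but finitely many have solutions on $[0,\tau]\times\Sigma$, and these can be chosen to converge to $g$ in $C^\infty$.*

**(d) Arbitrary initial data.** *Given any Cauchy and corner data, for every sufficiently small $\varepsilon$ there is a Taylor series along $\partial\Sigma$ such that every $\hat\gamma$ with that series is compatible.*

The operator $\gamma_\varepsilon$ commutes with diffeomorphisms. Hence (b) answers Friedrich's question: *any two vacuum spacetimes as above are isometric near their initial slices, respecting $\Sigma$ and $\mathcal C$, if and only if their data for a sufficiently small $\varepsilon$ are related there by a diffeomorphism.*

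For example, the flat slab $\mathbb R\times[0,1]\times\mathbb T^{n-1}$ and the round solid cylinder are $\varepsilon$-regular for every $\varepsilon>0$. These are backgrounds at which the Dirichlet and the conformal conditions, respectively, fail.

The theorem is local in time and concerns smooth data. A fixed $\varepsilon$ covers an open set of solutions, and any compact family of solutions is covered by one $\varepsilon$. I do not claim that one $\varepsilon$ covers all solutions.

### Method

We start from Gianniotis's treatment of the Ricci flow with arbitrary initial metric [14], which builds on Anderson [6]. There, one Dirichlet condition is traded for a condition on the mean curvature, which removes the obstruction coming from the Gauss equation. The DeTurck vector field supplies the remaining boundary conditions. Uniqueness follows from harmonic maps that fix the boundary.

By [16], his boundary data cannot be used unchanged for the hyperbolic problem. We keep the scheme but apply DeTurck's trick twice, in $M$ and in $\mathcal C$, and match the two DeTurck fields on $\mathcal C$. By the Gauss equation, the trace of (1.1) is a prescribed mean curvature equation. The Codazzi equation says that $\mathrm{id}:(\mathcal C,\gamma)\to(\mathcal C,\hat\gamma)$ is a wave map. One coupling that would lose derivatives remains, and it cancels in the energy identity (3.11).

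Condition (1.1) has the form of the junction condition for a Dvali–Gabadadze–Porrati brane [10] carrying a wave map. The linear gauge below is related to that of Luty–Porrati–Rattazzi [17]. The use of the Bianchi identity for a prescribed Ricci-type tensor goes back to DeTurck [8]. Treating the normal displacement of $\mathcal C$ as a separate unknown in a Nash–Moser scheme follows [3].

## 2. Identities and formal solutions

Put $a=1/\varepsilon$, $\kappa=1/(n-2)$, $\hat S=a^2\hat\gamma$, and
$$\begin{aligned}
E&=\operatorname{Ric}_g-\Lambda g,\\
S&=a^2\gamma_\varepsilon=\operatorname{Ric}_\gamma+a(A+\kappa H\gamma)+a^2\gamma,\\
\Phi&=H^2-|A|^2+a(1+n\kappa)H+na^2+(n-1)\Lambda,\\
B&=\partial\Phi/\partial A=2(H\gamma-A)+a(1+n\kappa)\gamma .
\end{aligned}$$
The tensor $B$ is a positive multiple of $b_\varepsilon$.

For either metric, let $\beta=\operatorname{div}-\frac12d\operatorname{tr}$ be the Bianchi operator, and let $\delta^*$ be the symmetrized covariant derivative. We identify vectors with one-forms, and $\top$ denotes restriction to $T\mathcal C$.

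The value of $\kappa$ gives $\beta_\gamma(A+\kappa H\gamma)=\operatorname{div}A-dH$. So the Bianchi, Codazzi and Gauss identities read, for **every** metric $g$,
$$\beta_gE=0,\qquad \beta_\gamma S=aE(\nu,\cdot)^\top,\qquad \operatorname{tr}_\gamma S-\Phi=\operatorname{tr}_gE-2E(\nu,\nu).\tag{2.1}$$
In coordinates,
$$(\beta_\gamma S)_l=\gamma^{ij}\big(\partial_iS_{jl}-\tfrac12\partial_lS_{ij}-\Gamma^m_{ij}S_{ml}\big).\tag{2.2}$$
*Flat* will mean vanishing to infinite order at $t=0$.

**Lemma 2.** *(i) Let $g_1,g_2$ be formal solutions with the same data. Then $\Psi^*g_2-g_1$ is flat for some diffeomorphism $\Psi$, defined near $\Sigma$, which fixes $\Sigma$ and $\mathcal C$ pointwise.*

*(ii) If compatible data converge to the data of a formal solution $g$, then they have formal solutions converging to $g$ in $C^\infty$.*

*Proof.* Extend a formal solution $g$ smoothly across $\Sigma$ and $\mathcal C$. Gaussian coordinates off the extended initial slice give $g=\Theta^*\tilde g$, where $\tilde g=-dt^2+q(t)$ and $\Theta|_\Sigma=\mathrm{id}$. The evolution equations determine the Taylor series of $\tilde g$ at every point of $\Sigma$, continuously in $(q,K)$.

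Let $\iota=\Theta|_{\mathcal C}$. The corner datum determines its 1-jet along $\partial\Sigma$. By (2.1), the embedding $\iota$ satisfies
$$\beta_\gamma\hat S=0,\qquad \Phi=\operatorname{tr}_\gamma\hat S$$
to infinite order, where $\gamma=\iota^*\tilde g$. This is a second-order system for $\iota$.

Write $\partial_t^2\iota=\iota_*X+\varphi\nu$ in coordinates. By (2.2), $\partial_t^2\iota$ enters the first equation only through $-\gamma^{tt}\hat S(X,\cdot)$. The function $\Phi$ is affine in $A_{tt}$, with coefficient $B^{tt}$ independent of $A_{tt}$. So $\partial_t^2\iota$ enters the second equation only through $-B^{tt}\varphi$. By regularity we can solve for $\partial_t^2\iota$. Hence the data determine the Taylor series of $\iota$, continuously.

Below, $\exp$ refers to an auxiliary connection, and fields on $\mathcal C$ are extended constantly along a collar and cut off.

For (i), we have $\iota_1=\exp_{\iota_2}W$ with $W$ flat. Put $\Theta_2'=\exp_{\Theta_2}W$. Then $\Psi=(\Theta_2')^{-1}\circ\Theta_1$ has the required properties.

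For (ii), write $\iota_j=\exp_\iota W_j$. The Taylor coefficients of $W_j$ tend to zero. So the formal power series $(\exp_\Theta W_j)^*\tilde g_j$ solve the $j$-th problem and converge coefficientwise to the series of $g$. By Borel's lemma, the Taylor series map is a surjection of Fréchet spaces, and is therefore open. These series thus lift to metrics converging to $g$. ∎

*Proof of Theorem 1(d).* Solve the evolution equations for $\tilde g=-dt^2+q(t)$ as a power series. As usual, the constraints and the Bianchi identity imply that $E(\tilde g)$ is flat. Realize the series by Borel's lemma. Choose any $\Theta$ fixing $\Sigma$ such that $g_0=\Theta^*\tilde g$ has the given corner datum. Then $g_0$ is $\varepsilon$-regular for small $\varepsilon$, and the Taylor series of $\gamma_\varepsilon(g_0)$ is the one required. ∎

## 3. A linear hyperbolic system

### Conventions

Fix an $\varepsilon$-regular metric $g_*$ on $[0,\tau_*]\times\Sigma$, and extend it regularly to $t\ge-\tau_1$ for some $\tau_1>0$. From now on,
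$$M_t=[-\tau_1,t]\times\Sigma,\qquad \mathcal C_t=[-\tau_1,t]\times\partial\Sigma,\qquad 0<\tau\le\tau_*.$$
A field is *retarded* if it is smooth and vanishes for $t\le0$. We write $|\cdot|_s$ for the $C^s$ norm on $M_\tau$ or $\mathcal C_\tau$.

The metric $g$ ranges over a small $C^d$-ball $\mathcal U$ about $g_*$ on $M_\tau$. The integer $d$ depends only on $n$ and is increased finitely many times. **All constants are independent of $\tau$ and of $g\in\mathcal U$.** The Sobolev, trace and interpolation constants are uniform because $\tau_1$ is fixed.

Extend the vector field $T$ for $g_*$ to a future timelike field on $M_{\tau_*}$, and normalize it with respect to $g$. All coefficients $c$ below satisfy $|c|_s\le C_s(1+|g|_{s+d})$, as do all smooth functions of a fixed finite jet of $g$. The symbol $L(\cdots)$ denotes a linear expression in its arguments with such coefficients.

### The system

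The unknowns are a section $w$ of a vector bundle over $M_\tau$ and a finite list $z=(z_r)$ of tensor fields on $\mathcal C_\tau$. On a collar of $\mathcal C$ the bundle splits, with $w=(w_D,w_S,w_N)$. Any of these parts may be absent.

If $w_N$ is present, then $w_N=(\alpha,\theta,v)$. Here $\theta$ and $v$ are scalars, and along $\mathcal C$ the field $\alpha$ is a one-form on $\mathcal C$ with $\alpha(T)=0$. In this case $z_1=f_1$ and $z_2=f_2$ are scalars.

Use positive definite fibre metrics and metric connections $D$ that respect all these splittings. On $\alpha$, use $\gamma$ and the projection to $T^\perp$ of its Levi-Civita connection. Put
$$\ell_0=L(w,z),\qquad \ell_1=L(w,z,Dz,Dw_D,Dw_S).$$
Here $Dw_D$ and $Dw_S$ include normal derivatives. Note that $\ell_1$ contains no derivative of $w_N$.

Let the forms $B_r$ be uniformly $T$-hyperbolic, let $Z_1,Z_2$ be vector fields on $\mathcal C$, and let $\mu>0$ be a constant. Consider
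$$\Box_gw=L(w,Dw)+F\quad\text{in }M_\tau,\tag{3.1}$$
with the following equations on $\mathcal C_\tau$, in which $G$ stands for the various boundary sources:
$$w_D=L(z),\tag{3.2}$$
$$(D_\nu+\mu D_T)w_S=L(w,z,Dz)+G,\tag{3.3}$$
$$B_r^{ij}D_iD_jz_r=\ell_1+G.\tag{3.4}$$
If $w_N$ is present, replace (3.4) for $r=1,2$ by
$$B_r^{ij}D_i(D_jf_r+\alpha_j)-Z_r\theta=\ell_1+G,\tag{3.5}$$
and add
$$D_\nu\alpha+(\mu\,d\theta+B_1df_1+B_2df_2)^\perp=\ell_0,\tag{3.6}$$
$$\nu\theta-\mu\,\nu v+2\mu\,T\theta-\mu\operatorname{div}\alpha=\ell_1+G,\qquad v=-\mu\theta.\tag{3.7}$$
The symbol $\perp$ denotes projection to $T^\perp$.

**Proposition 3.** *If $w_N$ is present, assume $\mu\le\mu_0$, where $\mu_0>0$ does not depend on the lower-order terms $L,\ell_0,\ell_1$. For retarded $F,G$, the system has a unique retarded solution, and*
$$|(w,z)|_s\le C_s\big(|(F,G)|_{s+d}+|g|_{s+d}|(F,G)|_d\big).\tag{3.8}$$

*Proof.* We estimate a slightly more general system, uniformly in a parameter $\eta\in[0,1]$:

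- add $-\eta\Box_\gamma\alpha$ to the left side of (3.6);
- add $-\eta\Box_\gamma\theta$ to the left side of the first equation of (3.7);
- allow sources $G_D$ in (3.2) and $N|_{\mathcal C}+\eta^{1/2}G$ in (3.6), where $N$ is a retarded field on the collar.

Put
$$e(t)=\int_{\Sigma_t}\big(|Dw|^2+|w|^2\big)+\int_{\partial\Sigma_t}\big(|Dz|^2+|z|^2+\eta|D^{\mathcal C}(\alpha,\theta)|^2\big),$$
$$I(t)=\int_0^te+\|F\|^2_{L^2(M_t)}+\|G\|^2_{L^2(\mathcal C_t)}+\|G_D\|^2_{H^1(\mathcal C_t)}+\|N\|^2_{H^1(M_t)},$$
where $D^{\mathcal C}$ denotes derivatives tangent to $\mathcal C$. We first prove $e\le CI$.

**Step 1: the Dirichlet and Sommerfeld parts.** The multipliers $D_Tw$ and $D_\nu w$ give the usual energy and Rellich identities:
$$\begin{gathered}
\mathcal E[w](t)=\int_{\mathcal C_t}\langle D_\nu w,D_Tw\rangle+O(I),\\
\Big|\int_{\mathcal C_t}\big(|D_\nu w|^2-\gamma^{ij}\langle D_iw,D_jw\rangle\big)\Big|\le C\big(\mathcal E[w](t)+I\big).
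\end{gathered}\tag{3.9}$$
Here $\mathcal E[w](t)\simeq\int_{\Sigma_t}|Dw|^2$. Both identities also hold for $w_D$ and $w_S$ separately, after cutting off to the collar.

The tangential derivatives of $w_D$ are $O(I^{1/2})$ in $L^2(\mathcal C_t)$, by (3.2). Thus (3.9) gives $\|D_\nu w_D\|^2\le CI^{1/2}\|D_\nu w_D\|+CI$.

For $w_S$, the first identity and (3.3) bound $\mathcal E[w_S]+\|D_Tw_S\|^2+\|D_\nu w_S\|^2$ by $CI$. The second identity then bounds the remaining derivatives. Therefore
$$\|\ell_1\|^2_{L^2(\mathcal C_t)}\le CI.\tag{3.10}$$

On $\mathcal C$, the multiplier $D_Tz_r$ gives
$$\mathcal E[z_r](t)=-\int_{\mathcal C_t}\langle B_r^{ij}D_iD_jz_r,D_Tz_r\rangle+O(I).$$
By $T$-hyperbolicity, $\mathcal E[z_r](t)\simeq\int_{\partial\Sigma_t}|Dz_r|^2$. So $\mathcal E[z_r]\le CI$ whenever $z_r$ obeys (3.4). The undifferentiated terms of $e$ are at most $C\int_0^te$. This proves $e\le CI$ when $w_N$ is absent.

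**Step 2: three boundary integrals.** Let $\varphi,\chi$ be retarded functions on the collar, and let $X,Y$ be vector fields on $\mathcal C$. Functions on $\mathcal C$ are extended constantly along the collar.

(i) We have
$$\Big|\int_{\mathcal C_t}\varphi\,X\chi\Big|\le C\|\varphi\|_{H^1(M_t)}\big(\|\chi\|_{H^1(M_t)}+\|\chi\|_{H^1(\Sigma_t)}\big).$$
To see this, let $x$ be the collar coordinate and $\rho(x)$ a cutoff. Write the integral as $\int\partial_x(\rho\varphi X\chi)$, and integrate $X$ by parts in the term $\rho\varphi X\partial_x\chi$. For the resulting term on $\Sigma_t$, use $\|\varphi\|_{L^2(\Sigma_t)}\le C\|\varphi\|_{H^1(M_t)}$.

(ii) If $W$ is tangent to $\partial\Sigma_t$, the same argument inside $\Sigma_t$ gives
$$\Big|\int_{\partial\Sigma_t}\varphi\,W\chi\Big|\le C\|\varphi\|_{H^1(\Sigma_t)}\|\chi\|_{H^1(\Sigma_t)}.$$

(iii) The divergence theorem for $\varphi\big((Y\chi)X-(X\chi)Y\big)$ gives
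$$\int_{\mathcal C_t}(X\varphi\,Y\chi-Y\varphi\,X\chi)=\int_{\partial\Sigma_t}\varphi\,W\chi+\int_{\mathcal C_t}\varphi\,X'\chi$$
for a vector field $X'$ on $\mathcal C$. Here $W$ is a multiple of $X(t)Y-Y(t)X$, and so is tangent to $\partial\Sigma_t$.

**Step 3: the cancellation.** Add the energy identities of $w$, $f_1$ and $f_2$. Up to $O(I)$, the right side is the integral over $\mathcal C_t$ of
$$\langle D_\nu\alpha,D_T\alpha\rangle+(\nu\theta-\mu\,\nu v)T\theta+\sum_{r=1}^2Tf_r\,\big(B_r^{ij}D_i\alpha_j-Z_r\theta\big).$$
Substitute (3.6) and (3.7). The terms containing $\eta$ contribute $-\eta\,\mathcal E[(\alpha,\theta)|_{\mathcal C}](t)+O(I)$, which has the favourable sign. Write
$$\mathcal N_B(f,\alpha)=B^{ij}\big(Tf\,D_i\alpha_j-D_if\,D_T\alpha_j\big).$$
The remaining integrand is
$$\begin{aligned}
&-2\mu(T\theta)^2+\Big(\ell_1+G-\sum_rZ_rf_r\Big)T\theta+\langle\ell_0+N,D_T\alpha\rangle\\
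&\quad+\mu\,\mathcal N_\gamma(\theta,\alpha)+\sum_r\mathcal N_{B_r}(f_r,\alpha)+\sum_r\big(Z_rf_r\,T\theta-Tf_r\,Z_r\theta\big).
\end{aligned}\tag{3.11}$$
By (3.10), the first two terms together integrate to at most $CI$. By (i), the third contributes at most $C(I+I^{1/2}e^{1/2})$.

Use a partition of unity and local frames for $\alpha$. Every term on the second line is then a sum of terms of types (iii) and (i). So only the integrals over $\partial\Sigma_t$ from (iii) remain.

- The one coming from $\mu\mathcal N_\gamma$ is at most $C_0\mu\,e$ by (ii), with $C_0$ independent of $\mu$.
- In the others, take $\chi=f_r$ and let $\varphi$ be a component of $(\alpha,\theta)$. Since
$$\|\varphi\|^2_{L^2(\partial\Sigma_t)}\le C\|\varphi\|_{L^2(\Sigma_t)}\|\varphi\|_{H^1(\Sigma_t)},$$
they are at most $CI^{1/4}e^{3/4}$.

Altogether,
$$c_0e\le C_0\mu\,e+C\big(I+I^{1/2}e^{1/2}+I^{1/4}e^{3/4}\big),$$
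with $c_0>0$ independent of $\mu$. For $\mu\le\mu_0=c_0/(2C_0)$ this gives $e\le CI$. Gronwall's inequality now bounds $e$ by the sources. In particular, solutions are unique.

**Step 4: higher derivatives.** Put
$$X_s(t)=\|w\|_{H^{s+1}(M_t)}+\|z\|_{H^{s+1}(\mathcal C_t)}+\eta^{1/2}\|(\alpha,\theta)\|_{H^{s+1}(\mathcal C_t)}.$$
Fix finitely many vector fields generating those tangent to $\mathcal C$. Differentiate the system at most $s$ times along them, using $D$. This preserves the splittings and the relation $v=-\mu\theta$. The derivatives satisfy the same system, with the commutators as additional sources.

Each commutator term has, for some $1\le j\le s$, a coefficient of $C^1$ norm at most $C(1+|g|_{j+d})$, and the following orders:

| Equation | Maximal order of the term | Counted in |
|---|---|---|
| (3.1) | $s+2-j$ in $w$ | $F$ |
| (3.2) | $s-j$ in $z$ | $G_D$ |
| (3.3)–(3.5), (3.7) | $s+2-j$ in $z$, $\ s+1-j$ in $w$ | $G$ |
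| (3.6) | $s+1-j$ in $(w,z)$ | $N$ |
| terms with a factor $\eta$ | $s+2-j$ in $(\alpha,\theta)$, tangentially | $\eta^{1/2}G$ |

Use the trace theorem for the third row. Then each term, in the norm in which it appears in $I$, is at most $C(1+|g|_{j+d})X_{s+1-j}$. By interpolation, and after increasing $d$, this is at most $C(X_s+|g|_{s+d}X_0)$.

The estimate $e\le CI$ thus controls all tangential derivatives. Since $\mathcal C$ is noncharacteristic, (3.1) gives the higher normal derivatives inductively, with the same interpolation. We obtain
$$X_s(t)^2\le C_s\int_0^tX_s^2+C_s\big(|(F,G)|_s^2+|g|_{s+d}^2X_0(\tau)^2\big).$$
Gronwall's inequality and Sobolev embedding give (3.8), uniformly in $\eta$.

**Step 5: existence.** Suppose first that $w_N$ is absent. For given $z$, equations (3.1)–(3.3) are a wave system whose principal part locally consists of scalar Dirichlet and Sommerfeld problems. Such a system has a unique smooth retarded solution; this is classical [15, 18]. When $F=G=0$ it satisfies, as in Steps 1 and 4,
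$$\|(w,Dw)\|_{H^s(\mathcal C_t)}\le C_s\|z\|_{H^{s+1}(\mathcal C_t)},$$
where $C_s$ may now depend on $g$.

Insert $(w,z)$ into the right side of (3.4), and solve these wave equations on $\mathcal C$ for a new field $\tilde z$. Differences of iterates satisfy
$$\|\tilde z\|^2_{H^{s+1}(\mathcal C_t)}\le C_s\int_0^t\|z\|^2_{H^{s+1}(\mathcal C_{t'})}\,dt'.$$
So the iteration converges on $[0,\tau]$ in every Sobolev norm.

If $w_N$ is present and $\eta>0$, add $(\alpha,\theta)|_{\mathcal C}$ to the list $z$ and regard $w_N$ as part of $w_D$. The regularized differential equations (3.5)–(3.7) then have the form (3.4), so a solution exists. Finally, let $\eta\to0$, using the uniform bounds (3.8) and the Arzelà–Ascoli theorem. ∎

## 4. The linearized Einstein equations

Let $g\in\mathcal U$, not necessarily vacuum. A prime denotes linearization at $g$. We write a variation of $g$ as
$$k=h+\mathcal L_Zg,\qquad Z|_{\mathcal C}=f\nu+Y,$$
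where $Y$ is tangent to $\mathcal C$. On $\mathcal C$ put
$$\omega=h(\nu,\cdot)^\top,\quad u=\tfrac12h(\nu,\nu),\quad \dot h=(\nabla_\nu h)^\top,\quad \sigma=h^\top+2fA,\quad \bar\omega=\omega+df .$$
The standard variation formulas are
$$\begin{gathered}
k^\top=\sigma+\mathcal L_Y\gamma,\qquad A'k=\tfrac12\dot h-\delta^*\bar\omega+\mathcal L_YA+L(h,f),\\
\operatorname{Ric}'\sigma=-\tfrac12\Box\sigma+\delta^*\beta\sigma+L(\sigma),\qquad 2\beta\delta^*V=\Box V+\operatorname{Ric}(V),\\
\beta_\gamma'(\sigma)S=-S(\beta_\gamma\sigma,\cdot)+L(\sigma).
\end{gathered}\tag{4.1}$$
The last follows from (2.2). The variations of $\gamma$, $A$, $S$ and $\Phi$ depend on $Z$ only through $f$ and $Y$. The field $Y$ contributes to each by its Lie derivative.

Define the two DeTurck fields
$$V=\beta_gh\quad\text{in }M,\qquad U=\beta_\gamma\sigma-a\bar\omega\quad\text{on }\mathcal C.$$
Introduce auxiliary scalars $v$ on $M$ and $p$ on $\mathcal C$, and put $m=H+an\kappa$. Given retarded symmetric tensors $P$ on $M$ and $Q$ on $\mathcal C$, the *reduced system* for $(h,v,f,p,Y)$ is
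$$E'h-\delta^*V=P,\qquad \Box_gv=0\qquad\text{in }M,\tag{4.2}$$
together with the following equations on $\mathcal C$:
$$S'k-\delta^*U=Q,\tag{4.3}$$
$$\beta_\gamma'(k^\top)S+S(U,\cdot)=aP(\nu,\cdot)^\top-\beta_\gamma Q,\tag{4.4}$$
$$\Phi'k+\langle k^\top,S\rangle=\operatorname{tr}_\gamma Q-\operatorname{tr}_gP+2P(\nu,\nu),\tag{4.5}$$
$$V^\top-U+\mu V(\nu)\,T=0,\tag{4.6}$$
$$\Box_\gamma p+\operatorname{div}\omega=0,\qquad u+mf+p=v=-\mu\,\omega(T).\tag{4.7}$$

**Lemma 4.** *The reduced system has the form (3.1)–(3.7).*

*Proof.* Write $\omega=\alpha-\theta T$, where $\theta=\omega(T)$ and $\alpha(T)=0$. Put $\zeta=\sigma+2a\kappa(f-p)\gamma$. Take
$$w=(h,v),\qquad w_D=(h^\top,u-v),\qquad w_N=(\alpha,\theta,v),\qquad z=(f,p,\zeta,Y).$$
This splitting does not depend on $\mu$.

Equation (4.2) is (3.1). The definition of $\zeta$ and the relation $u-v=-mf-p$ give (3.2). Note that $\dot h$ and $\nu(u-v)$ are of type $\ell_1$.

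By (4.1),
$$S'k-\delta^*U=-\tfrac12\Box_\gamma\sigma-a\kappa(\operatorname{div}\bar\omega)\gamma+\ell_1.$$
By (4.7), $\operatorname{div}\bar\omega=\Box_\gamma(f-p)$. So (4.3) is $\Box_\gamma\zeta=\ell_1+G$.

In (4.4) the two occurrences of $\beta_\gamma\sigma$ cancel, leaving $-S(\Box_\gamma Y+a\bar\omega,\cdot)+\ell_1$. Since $S$ is nondegenerate, (4.4) is $\Box_\gamma Y=\ell_1+G$.

Equation (4.5) is $B^{ij}D_i(D_jf+\omega_j)=\ell_1+G$. This and the equation for $p$ are (3.5), with
$$(f_1,B_1)=(f,B),\qquad (f_2,B_2)=(p,\gamma^{-1}),\qquad Z_r^i=B_r^{ij}T_j.$$

It remains to expand (4.6). Write $\nabla_\nu\omega$ for $(\nabla_\nu h)(\nu,\cdot)^\top$. Then
$$\begin{aligned}
V^\top&=\nabla_\nu\omega+\beta_\gamma h^\top-du+\ell_0,\\
U&=\beta_\gamma h^\top+\big(2A-(H+a)\gamma\big)df+\ell_0,\\
V(\nu)&=\nu u+\operatorname{div}\omega-\tfrac12\operatorname{tr}_\gamma\dot h+\ell_0=\nu v+\operatorname{div}\alpha-T\theta+\ell_1 .
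\end{aligned}$$
The key identity is
$$(H+a)\gamma-2A=B-m\gamma.$$
It makes the tensor $B$ of (4.5) reappear in (4.6), with the sign needed in (3.11). Using (4.7), we get
$$V^\top-U=\nabla_\nu\omega+\mu\,d\theta+B\,df+dp+\ell_0.$$
The $T^\perp$-component of (4.6) is therefore (3.6). Its value on $T$ is (3.7), because $\gamma(T,T)=-1$. ∎

Fix $\mu\in(0,\mu_0]$ from now on.

**Proposition 5.** *Let $P,Q$ be retarded, with $\beta_gP=0$. There is a retarded $k$ such that*
$$|k|_s\le C_s\big(|(P,Q)|_{s+d}+|g|_{s+d}|(P,Q)|_d\big),\tag{4.8}$$
$$|E'k-P|_0+|S'k-Q|_0\le C\,\|E(g)\|_{C^d(t\ge0)}\,|(P,Q)|_d.\tag{4.9}$$

*Proof.* Solve the reduced system by Proposition 3. Extend $f\nu+Y$ to a vector field $Z$ using the collar, and put $k=h+\mathcal L_Zg$. This gives (4.8), and
$$E'k=P+\delta^*V+\mathcal L_ZE,\qquad S'k=Q+\delta^*U.\tag{4.10}$$
We must estimate $V$ and $U$. Write $\mathrm{err}$ for any bilinear differential expression of bounded order in $E(g)$ and $(h,Z)$.

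Linearize the three identities (2.1) in the direction $k$, and substitute (4.10). Using $\beta_gP=0$, (4.4) and (4.5) respectively, we obtain
$$\Box_gV+\operatorname{Ric}_g(V)=\mathrm{err},\tag{4.11}$$
$$\tfrac12\big(\Box_\gamma U+\operatorname{Ric}_\gamma(U)\big)-S(U,\cdot)=a\,(\delta^*V)(\nu,\cdot)^\top+\mathrm{err},\tag{4.12}$$
$$\operatorname{div}_\gamma U=\operatorname{div}_\gamma V^\top+HV(\nu)-(\nabla_\nu V)(\nu)+\mathrm{err}.\tag{4.13}$$

Now take
$$w=V,\qquad w_D=V^\top+\mu V(\nu)T,\qquad w_S=V(\nu),\qquad z=U.$$
Equation (4.6) says $w_D=z$. Substituting it into (4.13) cancels $\operatorname{div}_\gamma V^\top$ and leaves
$$(\nu+\mu T)w_S=L(w)+\mathrm{err}.$$
Equations (4.11) and (4.12) have the forms (3.1) and (3.4). So Proposition 3, without $w_N$, gives $|(V,U)|_1\le C|\mathrm{err}|_d$. Since $h$ and $Z$ are retarded, $\mathrm{err}$ involves $E(g)$ only for $t\ge0$. Now (4.10) gives (4.9). ∎

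**Proposition 6.** *If $E(g)=0$ for $t\ge0$, then every retarded $k$ with $\beta_gk=0$ satisfies*
$$|k|_0\le C\big(|E'k|_d+|S'k|_d\big).$$

*Proof.* We first prove the following claim, which needs no gauge condition.

*If $k$ is retarded and $E'k=0$, $S'k=0$, then $k=\mathcal L_Xg$ for a retarded $X$ with $X|_{\mathcal C}=0$.*

We look for $X$, with $X|_{\mathcal C}=f\nu+Y$, such that $h=k-\mathcal L_Xg$ satisfies $V=0$, $U=0$ and (4.7). For this $h$,
$$\begin{gathered}
\sigma=k^\top-\mathcal L_Y\gamma,\qquad u=\tfrac12k(\nu,\nu)-g(\nabla_\nu X,\nu),\\
\bar\omega=k(\nu,\cdot)^\top-(\nabla_\nu X)^\top+A(Y,\cdot).
\end{gathered}$$
Introduce a one-form $\xi$ on $\mathcal C$, and impose
$$\begin{aligned}
\Box_gX+\operatorname{Ric}_g(X)&=\beta_gk,\\
\Box_\gamma Y+\operatorname{Ric}_\gamma(Y)&=\beta_\gamma k^\top-a\bar\omega,\\
\Box_\gamma\xi-\operatorname{Ric}_\gamma(\xi)&=-\bar\omega,\\
u+\mu\big(\bar\omega(T)-Tf\big)+(m+1)f+\operatorname{div}\xi&=0.
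\end{aligned}$$
Take $w=X$, $w_D=X^\top$, $w_S=g(X,\nu+\mu T)$ and $z=(Y,\xi)$. The last equation becomes
$$(\nu+\mu T)w_S=L(w,z,Dz)+G.$$
So this system has the form (3.1)–(3.4), and Proposition 3 provides a retarded solution.

The first two equations say that $V=0$ and $U=0$. Put $p=f+\operatorname{div}\xi$. Since $\operatorname{div}(\Box_\gamma-\operatorname{Ric}_\gamma)=\Box_\gamma\operatorname{div}$ on one-forms, the third equation gives $\Box_\gamma p+\operatorname{div}\omega=0$. Let $v$ be the retarded solution of $\Box_gv=0$ with $v|_{\mathcal C}=-\mu\,\omega(T)$. The fourth equation completes (4.7).

Thus (4.2), (4.3), (4.6) and (4.7) hold with $P=Q=0$. So do (4.4) and (4.5), by the linearization of (2.1). Uniqueness in Proposition 3 gives $h=0$, $f=0$ and $Y=0$. This proves the claim.

Now let $k$ be as in the statement. Then $P=E'k$ satisfies $\beta_gP=0$. Apply Proposition 5 to $P$ and $Q=S'k$. By (4.9), the resulting $k_1$ satisfies $E'k_1=P$ and $S'k_1=Q$ exactly. By the claim, $k-k_1=\mathcal L_Xg$, where
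$$\Box_gX+\operatorname{Ric}_g(X)=-\beta_gk_1,\qquad X|_{\mathcal C}=0.$$
The estimate follows from (3.8) and (4.8). ∎

## 5. Proof of Theorem 1

### The iteration

Suppose that $R(g)=(E(g),S(g)-\hat S)$ is flat. We restrict it to $t\ge0$ and extend it by zero, so that it is retarded.

**Lemma 7.** *Let $g_0$ lie in the ball concentric with $\mathcal U$ of half the radius, and let $R(g_0)$ be flat. If $|R(g_0)|_0$ is sufficiently small, there is $g\in\mathcal U$ such that $g-g_0$ is retarded, $R(g)=0$, and*
$$|g-g_0|_s\le C_s|R(g_0)|_0^{3/10}\quad\text{for all }s.$$
*The smallness threshold and each $C_s$ depend on bounds for finitely many derivatives of $g_0$ and $\hat S$, but not on $\tau$.*

*Proof.* We use a Nash–Moser iteration. It requires smoothing operators $J_\lambda$ that preserve retarded fields and satisfy, uniformly in $\tau$,
$$|J_\lambda k|_s\le C\lambda^{s-r}|k|_r,\qquad |k-J_\lambda k|_r\le C\lambda^{r-s}|k|_s\qquad(r\le s).$$
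To construct them, compose a standard smoothing operator on $\Sigma$ with convolution in time by $\lambda\psi(\lambda t)$. Here $\psi$ is a Schwartz function supported in $[0,\infty)$, with integral one and all higher moments zero. Such a function exists by [9].

Assume $R(g_0)\ne0$. Define $\lambda_0$ by $|R(g_0)|_0=\lambda_0^{-10d}$, and put $\lambda_{j+1}=\lambda_j^{3/2}$.

Given $g_j\in\mathcal U$, let $R_j=R(g_j)$. By the Bianchi identity, Proposition 5 applies to $(P,Q)=-R_j$. Call its solution $k_j$, and set
$$g_{j+1}=g_j+J_{\lambda_j}k_j.$$
For $d$ sufficiently large, Proposition 5 gives
$$|k_j|_s\le C_s(1+|g_j|_{s+d}),\qquad |k_j|_2\le C|R_j|_d,\qquad |R_j+R'(g_j)k_j|_0\le C|R_j|_d^2.$$

The numbers $y_j=(1+|g_j|_{s+d})\lambda_j^{-3d}$ satisfy $y_{j+1}\le C_s\lambda_j^{-d/2}y_j$. They are therefore bounded, uniformly in $j$ and in $\lambda_0\ge2$. So, as long as the iterates remain in $\mathcal U$,
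$$|k_j|_s+|R_j|_s\le C_s\lambda_j^{3d}\quad\text{for all }s.$$

Assume inductively that $|R_j|_0\le\lambda_j^{-10d}$. Interpolation between orders $0$ and $13d$ gives $|R_j|_d\le C\lambda_j^{-9d}$, and hence $|k_j|_2\le C\lambda_j^{-9d}$. Interpolation between orders $0$ and $2s$ then gives
$$|k_j|_s\le C_s\lambda_j^{-3d}\quad\text{for all }s.\tag{5.1}$$
If $\lambda_0$ is large, summing (5.1) shows that $g_{j+1}\in\mathcal U$. Taylor's formula and (5.1) with $s=15d+2$ give
$$|R_{j+1}|_0\le C\big(|R_j|_d^2+|k_j-J_{\lambda_j}k_j|_2+|k_j|_2^2\big)\le C\lambda_j^{-18d}\le\lambda_{j+1}^{-10d}.$$
This closes the induction. By (5.1), $g_j$ converges in $C^\infty$ to a solution $g$ with $|g-g_0|_s\le C_s\lambda_0^{-3d}$. ∎

### Existence (a)

Let $g_*=g_0$ be a formal solution. It is $\varepsilon$-regular on some time interval. As $\tau\to0$, its norms stay bounded and $|R(g_0)|_0\to0$. So Lemma 7 applies for small $\tau$. Since $g-g_0$ is retarded, $g$ has the prescribed Cauchy and corner data.

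### Stability (c)

Take $g_*=g$. Lemma 2(ii) provides formal solutions of the perturbed problems which converge to $g$ in $C^\infty(M_\tau)$. Their residuals tend to zero. Lemma 7 corrects them to exact solutions, and the corrections tend to zero in $C^\infty$.

### Uniqueness (b)

Let $g_1,g_2$ be $\varepsilon$-regular solutions with the same data. By Lemma 2(i), we may assume that $g_2-g_1$ is flat. Extend both metrics so that they agree for $t\le0$, and extend $g_2$ smoothly across $\mathcal C$.

We fix the gauge as in [14], with wave maps in place of the harmonic map heat flow. Solve the wave map equation for a map $\Psi$ from $g_1$ to $g_2$, with $\Psi=\mathrm{id}$ on $\mathcal C$ and for $t\le0$. This is a semilinear wave system with Dirichlet data and a retarded source, so it has a smooth solution for a short time. For small $\tau$, the map $\Psi$ is $C^1$-close to the identity. It is therefore a diffeomorphism onto a neighbourhood of $\Sigma$ in $M$.

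Put $k=\Psi^*g_2-g_1$, which is retarded. By (2.2), applied in $M$, the wave map equation says exactly that $\beta_{g_1}k=0$. Since $\Psi$ fixes $\mathcal C$, both $g_1$ and $g_1+k$ satisfy (1.1) for $t\ge0$. Taylor's formula at $g_1$ gives
$$|E'k|_d+|S'k|_d\le C|k|_{d+2}^2.$$
Proposition 6 with $g=g_*=g_1$, followed by interpolation, yields
$$|k|_0\le C|k|_{d+2}^2\le C|k|_0\,|k|_{2d+4},$$
with $C$ independent of $\tau$. Since $k$ is retarded, $|k|_{2d+4}\to0$ as $\tau\to0$. Hence $k=0$ for small $\tau$.

Part (d) was proved in Section 2, so Theorem 1 is proved. ∎
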